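\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Bb}{\mathbb{B}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\Sp}{\operatorname{Sp}}

\begin{document}

\title[Universal dynamics in convex billiards]{Billiards in generic convex bodies have universal dynamics and elliptic islands}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every smooth convex body in $\R^{d+1}$ admits a perturbation, small in $C^r$ for any given $r<4$, after which a return map of its billiard approximates a prescribed symplectic map of the $2d$-ball. In particular, the bodies in a $C^2$-open and $C^r$-dense set have a totally elliptic periodic orbit, and the billiard in a $C^\infty$-generic body of this set is not ergodic. We also prove that for $C^\infty$-generic convex bodies the number of elliptic periodic orbits exceeds any given sequence infinitely often. Hence no convex billiard has all its long periodic orbits stably hyperbolic, which settles a problem of Bessa, Del Magno, Lopes Dias, Gaiv\~ao and Torres.
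\end{abstract}

\maketitle

\section{Introduction}

A particle that moves freely inside a convex body of $\R^{d+1}$, $d\geq1$, and bounces elastically off its boundary gives rise to a symplectic map of a $2d$-dimensional phase space, the billiard map. We ask which dynamics this map displays when the body is typical. A body is identified with an embedding of the $d$-sphere $S$ onto its boundary, and it is called smooth if the embedding is $C^\infty$. For non-integer $r$, the $C^r$-topology is the H\"older one.

For $d=1$, a smooth table with positive curvature has a positive measure set of caustics \cite{La}, so its billiard is never ergodic. For $d\geq2$ only ellipsoids have caustics \cite{Be,Gru}, and trajectories may drift towards the boundary \cite{CT}. Invariant tori are known to exist near suitably non-degenerate elliptic closed geodesics of the boundary \cite{Sv,KP}, but no such geodesic is known to exist in general. On the chaotic side, Bessa, Del Magno, Lopes Dias, Gaiv\~ao and Torres \cite{BDLGT} proved that the bodies in a $C^2$-open and dense set have a horseshoe. They left open whether the periodic orbits of large period can all be hyperbolic, for a body and for all its $C^2$-small perturbations.

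Let $\Bb$ be the closed unit ball of $\R^{2d}$. In the terminology of \cite{GT}, a \emph{renormalized iterate} of a billiard map $f$ is a map
$$
\Psi^{-1}\circ f^n\circ\Psi\colon\Bb\to\R^{2d},\qquad n\geq1 .
$$
Here $\Psi$ embeds a closed ball $\Bb'\supset\Bb$ in the interior of the phase space, it multiplies the symplectic form by a constant, and $f^n(\Psi(\Bb))\subset\Psi(\operatorname{int}\Bb')$. The main theorem says that these maps approximate any symplectic map.

\begin{theorem}\label{thm:main}
Let $F\colon\Bb\to\R^{2d}$ be a smooth symplectic embedding, $k\geq1$ an integer and $\delta>0$. There is a set of smooth convex bodies, $C^{k+1}$-open and $C^r$-dense for every $r<4$, whose billiard maps have a renormalized iterate at $C^k$-distance less than $\delta$ from $F$.
\end{theorem}

Thus every phenomenon that occurs robustly for some symplectic map of a ball occurs for a dense set of convex billiards. The case where $k=1$ and $F$ has a horseshoe contains \cite[Theorem 1.1]{BDLGT}. It also follows that the billiard in a Baire generic $C^3$ body of positive curvature is \emph{universal}: its renormalized iterates are $C^2$-dense in the symplectic embeddings of $\Bb$.

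The \emph{multipliers} of an orbit of period $n$ are the eigenvalues of $Df^n$ along it. The orbit is \emph{elliptic} if some multiplier is non-real and of modulus one, and \emph{totally elliptic} if all of them are. Taking a rotation for $F$, we obtain a substitute for Lazutkin's theorem in every dimension.

\begin{corollary}\label{cor:kam}
There is a set $\UU$ of smooth convex bodies, $C^2$-open and $C^r$-dense for every $r<4$, whose billiards have a totally elliptic periodic orbit. For the bodies in a $C^\infty$-open and $C^\infty$-dense subset of $\UU$, an iterate of the billiard map has invariant Lagrangian tori filling a set of positive measure. These billiards are not ergodic.
\end{corollary}

For $C^1$-generic symplectomorphisms, totally elliptic points come as an alternative to partial hyperbolicity \cite{SX}. There is no such alternative here. Moreover, the body can be perturbed in the $C^3$-topology, which is beyond the reach of Franks' lemma.

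Our second theorem concerns Birkhoff's problem of counting periodic orbits, and it holds in the $C^\infty$-topology.

\begin{theorem}\label{thm:growth}
Let $(K_n)$ be any sequence of positive integers and $m\geq1$. There is a $C^2$-open and $C^\infty$-dense set of smooth convex bodies having, for some $n\geq m$, at least $K_n$ elliptic orbits of minimal period $n$. For the bodies in a $C^\infty$-residual set this happens for infinitely many $n$.
\end{theorem}

In particular the problem of \cite{BDLGT} has a negative answer: no body satisfies the hypothesis of \cite[Theorem 1.4]{BDLGT}, even if stability is required only under $C^\infty$-small perturbations. Also, the number $P_n$ of periodic orbits of period $n$ generically satisfies $\limsup\frac1n\log P_n=\infty$, while the topological entropy is finite. The equality of these two quantities in \cite[Corollary 1.2]{BDLGT} must therefore be replaced by the assertion that both are positive, which is what the horseshoe provides.

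The results above rest on two perturbation theorems. In both, $\phi$ is a smooth body with positive curvature whose boundary carries a simple closed geodesic. Such bodies are $C^\infty$-dense, and nothing is assumed about the stability of the geodesic.

\begin{theorem}\label{thm:arc}
For all large $n$ there is a smooth convex body $\phi_n$, with $\|\phi_n-\phi\|_{C^j}=O(n^{-2})$ for every $j$, whose billiard has a smooth one-parameter family of orbits of minimal period $n$. All the reflection points of these orbits are distinct, and every orbit of the family has the multiplier $1$.
\end{theorem}

\begin{theorem}\label{thm:real}
Let $r<4$ and let $F,k,\delta$ be as in Theorem~\ref{thm:main}. There are smooth convex bodies $\tilde\phi_n$, converging to $\phi$ in $C^r$, such that for all large $n$ the billiard map $f$ of $\tilde\phi_n$ has a renormalized iterate $\Psi^{-1}\circ f^n\circ\Psi$ at $C^k$-distance less than $\delta$ from $F$. The sets $f^i(\Psi(\Bb))$, $0\leq i<n$, are pairwise disjoint.
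\end{theorem}

The idea of Theorem~\ref{thm:real} is as follows. An orbit with $n$ reflections along the geodesic has $d-1$ transverse degrees of freedom, which follow the geodesic flow and may be strongly hyperbolic. It has one more degree of freedom, the sliding of the reflection points along the geodesic. This one is very sensitive: a ripple of height $n^{-4}$ and wavelength $n^{-1}$ acts on it at order one. We use a slightly higher ripple to magnify the sliding by a factor of almost $n$. While it is magnified, a $C^r$-small perturbation couples it strongly to the transverse motion. Commutators of these couplings then give control of the transverse motion itself.

The size of the ripple explains the restriction $r<4$. We do not know whether Theorem~\ref{thm:main} or the density of $\UU$ holds for $r\geq4$, and we do not exclude the existence of individual ergodic smooth bodies when $d\geq2$.

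Several ingredients come from earlier work. The formal series in section~\ref{sec:arc} is that of Lazutkin and Marvizi--Melrose \cite{La,MM}, applied to a space curve as in the wire billiards of \cite{BMT}. Families of periodic orbits are viewed as curves tangent to a distribution on the space of polygons, as in \cite{BZ}. Passing from a degenerate family to fast growth is the method of \cite{Ka,As}. The argument of section~\ref{sec:lens} belongs to geometric control theory \cite{Ju}, which was applied to Franks' lemma in \cite{LRR}, and its last step is a form of Turaev's approximation theorem \cite{Tu}.

When $d=1$, Kaloshin and Zhang \cite{KZ} proved the density of tables with a whole circle of periodic orbits, from which Theorem~\ref{thm:growth} follows in that case. Further planar results include highly degenerate periodic orbits \cite{Ca}, horseshoes for generic analytic tables \cite{BFLS} and, outside the class covered by Lazutkin's theorem, strictly convex ergodic tables \cite{FH}.

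Section~\ref{sec:setup} contains the setting and two elementary perturbations. In section~\ref{sec:proof} the results stated first are deduced from Theorems~\ref{thm:arc} and~\ref{thm:real}. Theorem~\ref{thm:arc} is proved in section~\ref{sec:arc}. Section~\ref{sec:lens} treats a model control problem, and section~\ref{sec:real} realizes this model by billiards.

\section{Billiard map}\label{sec:setup}

\subsection{Bodies and phase space}

Let $\BB^r$ be the space of $C^r$ embeddings $\phi\colon S\to\R^{d+1}$ whose image $\Gamma$ has positive definite second fundamental form with respect to the inward unit normal $N$. It is a Baire space. Since $\BB^\infty$ is $C^2$-open and $C^\infty$-dense among smooth convex bodies \cite[section 2.2]{BDLGT}, we work in $\BB^\infty$.

A unit vector $v$ at $\phi(q)$ pointing strictly inwards is identified with the covector $\langle v,D\phi(q)\,\cdot\rangle$. The interior of the phase space then becomes an open subset of $T^*S$. The billiard map is the symplectic map generated by the chord length $L(q,q')=|\phi(q')-\phi(q)|$:
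\begin{equation}\label{eq:gen}
f\bigl(q,-\partial_1L(q,q')\bigr)=\bigl(q',\partial_2L(q,q')\bigr).
\end{equation}
The matrix $\partial_1\partial_2L$ is invertible for $q\neq q'$. Consequently $C^{k+1}$-close bodies have billiard maps that are $C^k$-close on compact subsets of the interior.

\subsection{Periodic orbits}

Consider an inscribed polygon with vertices $p_i$, $i\in\Z/n\Z$, and let $e_i$ be the unit vector from $p_i$ to $p_{i+1}$. The polygon is a billiard orbit exactly when
$$
e_i-e_{i-1}=2\sin\theta_i\,N(p_i)
$$
for all $i$. Here $\theta_i$ is the angle between the chords and the tangent hyperplane at $p_i$. In local coordinates centred at the vertices, the linearization of \eqref{eq:gen} is the Jacobi equation
$$
C_{i-1}^\top\, v_{i-1}+A_i\, v_i+C_i\, v_{i+1}=0,
$$
where $A_i$ and $C_i$ are the blocks of the Hessian of the perimeter. For $|\lambda|=1$, the left-hand side acts on the sequences with $v_{i+n}=\lambda v_i$ as a Hermitian matrix $J(\lambda)$ of size $nd$, continuous in $\lambda$. This matrix is singular if and only if $\lambda$ is a multiplier.

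We call an orbit \emph{stably elliptic} if $1$ is not a multiplier and its continuation to every $C^2$-close body is elliptic.

\begin{lemma}\label{lem:ell}
Suppose that a periodic orbit with $n\geq3$ distinct reflection points has the multiplier $1$. Then it can be made stably elliptic by an arbitrarily $C^\infty$-small perturbation, supported in any given neighbourhood of its reflection points.
\end{lemma}

\begin{proof}
In coordinates $q$ centred at $p_i$, add to $\phi$ the term $-t\chi(q)|q|^2N(p_i)/(4\sin\theta_i)$, where $\chi$ is a cutoff equal to $1$ near $0$. The orbit is preserved. The gradient of the perimeter with respect to $p_i$ is $-2\sin\theta_i\,N(p_i)$, so $A_i$ becomes $A_i+tI$ and $J(\lambda)$ becomes $J(\lambda)+tI$.

Order the eigenvalues $\gamma_j(\lambda)$ of $J(\lambda)$ increasingly, and choose $j$ with $\gamma_j(1)=0$. Take $\lambda_1$ in the open upper half of the unit circle that is not a multiplier, so that $\gamma_j(\lambda_1)\neq0$. Let $t$ be small and of sign opposite to that of $\gamma_j(\lambda_1)$. Then $J(1)+tI$ is invertible, and $\gamma_j+t$ has opposite signs at $1$ and $\lambda_1$. Both facts persist under $C^2$-small perturbations. By the intermediate value theorem there is a multiplier on the open arc from $1$ to $\lambda_1$.
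\end{proof}

\subsection{Simple closed geodesics}

\begin{lemma}\label{lem:simple}
The bodies whose boundary carries a simple closed geodesic are $C^\infty$-dense in $\BB^\infty$.
\end{lemma}

\begin{proof}
For $d=1$ the boundary itself is such a geodesic. For $d=2$ one always exists, by the Lusternik--Schnirelmann theorem \cite{Gra}.

Let $d\geq3$, and let $c$ be a prime closed geodesic of $\Gamma$, which exists by the Lusternik--Fet theorem \cite{Kl}. It is nowhere tangent to itself, so only finitely many parameters are mapped to multiple points. Surround them by short disjoint intervals $I_a$. As $d\geq3$, almost every geodesic arc near $c|_{I_a}$ misses any given finite union of arcs. We may therefore replace the arcs $c|_{I_a}$, one after the other, by arbitrarily close pairwise disjoint geodesic arcs. Joining these to $c$ with cutoffs, we obtain closed curves $c_j\to c$ in $C^\infty$. They lie in $\Gamma$, are geodesic on every $I_a$, and are embedded for large $j$.

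Let $\nu_j$ be the principal normal of $c_j$ as a space curve, and put $Y_j=N-\nu_j/\langle\nu_j,N\rangle$ along $c_j$. This field is tangent to $\Gamma$ and orthogonal to $c_j'$. It vanishes on the $I_a$ and tends to zero in $C^\infty$. The parts of $c_j$ outside the $I_a$ have tubular neighbourhoods, of radius independent of $j$, which meet no other strand of $c_j$. Hence there are functions $h_j\to0$ in $C^\infty(\Gamma)$ with $h_j=0$ and $\nabla h_j=Y_j$ along $c_j$. The hypersurface $\{p+h_j(p)N(p)\}$ contains $c_j$, and its normal along $c_j$ is parallel to $N-Y_j$, that is, to $\nu_j$. So $c_j$ is a geodesic of this hypersurface.
\end{proof}

\subsection{Generic elliptic orbits}

A totally elliptic orbit with multipliers $e^{\pm2\pi i\alpha_j}$, $1\leq j\leq d$, is said to be \emph{of twist type} if two conditions hold. First, $\sum k_j\alpha_j\notin\Z$ for all integers with $1\leq\sum|k_j|\leq4$. Second, the matrix of first Birkhoff coefficients is invertible. These are open conditions on the $3$-jet of the return map. We use the following two known results, and only for Corollary~\ref{cor:kam}.

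\begin{theorem}[{\cite[Proposition 5.3]{BDLGT}}]\label{thm:KT}
For the bodies in a $C^\infty$-residual subset of $\BB^\infty$, every totally elliptic orbit of period at least $m_d=4\binom{2d+3}{4}$ is of twist type.
\end{theorem}

\begin{theorem}[KAM, \cite{Po,Do}]\label{thm:KAM}
Every neighbourhood of a totally elliptic fixed point of twist type of a $C^\infty$ symplectic map contains invariant Lagrangian tori whose union has positive measure.
\end{theorem}

\section{Proof of the main results}\label{sec:proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Density follows from Lemma~\ref{lem:simple} and Theorem~\ref{thm:real}. For openness, keep $n$ and the embedding $\Psi$ into $T^*S$ fixed, and use the continuous dependence of $f$ on the body. \qed

\medskip

For $k=2$ the same condition is open in $\BB^3$, and it is dense there because smooth bodies are. Intersecting over a countable dense set of maps $F$ and over $\delta=1,\frac12,\frac13,\dots$ gives the statement on universality made in the introduction.

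\subsection{Proof of Corollary~\ref{cor:kam}}

Let $\UU\subset\BB^\infty$ consist of the bodies with an orbit of minimal period at least $m_d$ whose $2d$ multipliers are distinct, non-real and of modulus one. A simple eigenvalue of a symplectic matrix cannot leave the unit circle under a small symplectic perturbation, so $\UU$ is $C^2$-open.

Apply Theorem~\ref{thm:real} with $k=1$ to a linear symplectic map $F$ with such eigenvalues. For small $\delta$, the renormalized iterate has a fixed point near $0$ with eigenvalues of the same kind. The corresponding billiard orbit has minimal period $n$, which is as large as we wish. By Lemma~\ref{lem:simple}, $\UU$ is $C^r$-dense for every $r<4$.

Let $\VV\subset\UU$ consist of the bodies with a totally elliptic orbit of twist type. This set is $C^4$-open, and it is $C^\infty$-dense in $\UU$ by Theorem~\ref{thm:KT}. For a body in $\VV$, Theorem~\ref{thm:KAM} provides the tori. Their points form a set of positive measure whose orbits are not dense, so the billiard is not ergodic. \qed

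\subsection{Proof of Theorem~\ref{thm:growth}}

Let $\mathcal O_m$ consist of the bodies having, for some $n\geq m$, at least $K_n$ stably elliptic orbits of minimal period $n$. This set is $C^2$-open. By Lemma~\ref{lem:simple} and Theorem~\ref{thm:arc}, any body is $C^\infty$-approximated by one with a family of orbits of some period $n\geq m$. Select $K_n$ members of the family. Their reflection points are distinct, so Lemma~\ref{lem:ell} applies to all of them with disjoint supports. Thus $\mathcal O_m$ is $C^\infty$-dense, and $\bigcap_m\mathcal O_m$ is residual. \qed

\section{Proof of Theorem~\ref{thm:arc}}\label{sec:arc}

From now on $\omega=2\pi/n$ and $\T=\R/2\pi\Z$. Estimates of functions are meant to hold for all their derivatives as well, with constants independent of $n$ and of the vertex considered. We write $O(\omega^\infty)$ for a quantity that is $O(\omega^j)$ for every $j$. The letter $\chi$ denotes a fixed cutoff, equal to $1$ near the origin and with small support.

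\subsection{Coordinates along the geodesic}

Let $c\colon\T\to\Gamma$ be the simple closed geodesic, and put $\sigma=|c'|$ and $T=c'/\sigma$. Then $T'=\kappa\sigma N$, where $\kappa>0$ is the normal curvature in the direction $T$. We use the Lazutkin parameter, for which $\kappa^2\sigma^3$ is constant. After a homothety of the body we may assume that $\kappa^2\sigma^3=4$.

The normal bundle of $c$ in $\Gamma$ is orientable, hence trivial. So there are tubular coordinates $(x,z)\in\T\times\R^{d-1}$, $|z|$ small, in which $\phi(x,0)=c(x)$ and the vectors $E_j=\partial_{z_j}\phi(x,0)$ satisfy
\begin{equation}\label{eq:frame}
\langle E_j,E_l\rangle=\sigma\,\delta_{jl},\qquad
\langle E_j,T\rangle=0,\qquad
\langle E_j',T\rangle=0 .
\end{equation}
The third identity follows from the second and from $T'=\kappa\sigma N$. If $d=1$ there is no variable $z$.

Let $s(x)$ be the arc length of $c$. For $y=x'-x>0$ small and $\bar x=(x+x')/2$, Taylor's formula gives
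\begin{equation}\label{eq:chord}
|c(x')-c(x)|=s(x')-s(x)-y^3R(\bar x,y),
\end{equation}
where $R$ is smooth and even in $y$, and $R(x,0)=\kappa^2\sigma^3/24=1/6$.

\subsection{An approximate family}

Put $\Delta(x,x')=y^3R(\bar x,y)$, a smooth antisymmetric function near the diagonal. For the moment $\omega$ is a small real variable. Given $X(x,\omega)$ such that $X-x$ is periodic in $x$, write $X_\pm=X(x\pm\omega,\omega)$ and
$$
\EE(X)=\partial_2\Delta(X_-,X)+\partial_1\Delta(X,X_+).
$$
For $\omega>0$ this equals $\langle e_+-e_-,c'(X)\rangle$, where $e_-$ and $e_+$ are the directions of the chords from $c(X_-)$ to $c(X)$ and from $c(X)$ to $c(X_+)$.

\begin{lemma}\label{lem:lind}
There is a smooth $X=x+O(\omega^2)$, even in $\omega$, with $\EE(X)=O(\omega^\infty)$.
\end{lemma}

\begin{proof}
If $X$ is even in $\omega$, then $\EE(X)$ is odd in $\omega$, by the antisymmetry of $\Delta$. Since $\Delta=y^3/6+O(y^5)$, it follows that $\EE(x)=O(\omega^5)$.

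Suppose that $X=x+O(\omega^2)$ is even and that $\EE(X)=\omega^{2j+3}r_j(x)+O(\omega^{2j+5})$ for some $j\geq1$. We have
$$
\int_\T\EE(X)\,\partial_xX\,dx=\int_\T\frac{d}{dx}\Delta(X,X_+)\,dx=0,
$$
so $r_j$ has mean zero and $X_j''=r_j$ has a periodic solution. The term $y^3/6$ contributes $\frac12(X-X_-)^2-\frac12(X_+-X)^2$ to $\EE$. Adding $\omega^{2j}X_j$ to $X$ therefore changes $\EE$ by $-\omega^{2j+3}X_j''+O(\omega^{2j+4})$. By parity, the new error is $O(\omega^{2j+5})$. Borel's lemma sums the resulting formal series.
\end{proof}

Set $c_\omega=c\circ X(\cdot,\omega)$, and let $\nu_\omega(x)$ be the unit vector in the direction of $(e_+-e_-)/\omega$. The latter quotient extends smoothly to $\omega=0$ as an even function, with value $\kappa\sigma N$. Thus
\begin{equation}\label{eq:approx}
c_\omega=c+O(\omega^2),\qquad
\nu_\omega=N\circ c+O(\omega^2),\qquad
\langle\nu_\omega,c_\omega'\rangle=O(\omega^\infty).
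\end{equation}

\subsection{An exact family}

For a polygon $\mathbf p=(p_i)_{i\in\Z/n\Z}$ in $\R^{d+1}$, let $\nu_i(\mathbf p)$ be the unit vector in the direction of $e_i-e_{i-1}$. Put $p_i^0(t)=c_\omega(i\omega+t)$, and consider the differential equation
\begin{equation}\label{eq:ode}
\dot p_i=\dot p_i^0-\langle\dot p_i^0,\nu_i(\mathbf p)\rangle\,\nu_i(\mathbf p),
\qquad \mathbf p(0)=\mathbf p^0(0).
\end{equation}
Along its solution, each vertex moves orthogonally to $\nu_i(\mathbf p)$.

Substitute $t=\omega^2\tau$ and $p_i=p_i^0(t)+\omega^2Y_i(\tau)$. Then $(e_i-e_{i-1})/\omega$ is a function of $\tau,Y_{i-1},Y_i,Y_{i+1}$ with uniformly bounded derivatives, and it is bounded away from zero when $\max_i|Y_i|$ is small. So \eqref{eq:ode} takes the form
$$
\frac{dY_i}{d\tau}=\Xi_i(\tau,Y_{i-1},Y_i,Y_{i+1}),\qquad Y_i(0)=0,
$$
where all the derivatives of $\Xi_i$ are uniformly bounded. By \eqref{eq:approx}, $\Xi_i(\tau,0,0,0)=O(\omega^\infty)$. Gronwall's inequality in the maximum norm shows that the solution exists for $|\tau|\leq1$ and that $Y_i=O(\omega^\infty)$. Differentiating the equation gives the same bound for the derivatives of $Y_i$.

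For $|t|\leq\omega^2$ define
\begin{align*}
\tilde c(i\omega+t)&=c_\omega(i\omega+t)+\chi(\tau)\,\omega^2Y_i(\tau),\\
\hat\nu(i\omega+t)&=\nu_\omega(i\omega+t)+\chi(\tau)\bigl[\nu_i(\mathbf p(t))-\nu_i(\mathbf p^0(t))\bigr],
\end{align*}
and elsewhere let $\tilde c=c_\omega$ and $\hat\nu=\nu_\omega$. Let $\tilde\nu$ be the normalized component of $\hat\nu$ orthogonal to $\tilde c'$. By \eqref{eq:approx}, $\tilde c=c+O(\omega^2)$ and $\tilde\nu=N\circ c+O(\omega^2)$. For $t$ near $0$ we have $\tilde c(i\omega+t)=p_i(t)$ and $\tilde\nu(i\omega+t)=\nu_i(\mathbf p(t))$.

\subsection{The perturbed body}

Define
\begin{equation}\label{eq:phin}
\phi_n(x,z)=\phi(x,z)+\chi(z)\Bigl[\tilde c(x)-c(x)-\sum_jz_j\langle E_j(x),\tilde\nu(x)\rangle\,\tilde\nu(x)\Bigr],
\end{equation}
and $\phi_n=\phi$ outside the tube. Then $\phi_n-\phi=O(\omega^2)$, so $\phi_n\in\BB^\infty$ for large $n$. Its image contains the embedded curve $\tilde c$ and has normal $\tilde\nu$ along it. Hence the polygons $\mathbf p(t)$, for $t$ near $0$, are billiard orbits, and all their vertices are distinct. Their derivative in $t$ is a non-zero $n$-periodic solution of the Jacobi equation, so $1$ is a multiplier. \qed

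\section{Controlling the return map: systems of lenses}\label{sec:lens}

\subsection{The model}

Write the points of $\R^{2d}$ as $(\xi,\eta)$, with positions $\xi=(\psi,\zeta)\in\R\times\R^{d-1}$ and momenta $\eta=(\mu,w)$. Let $B(t)$ and $D(t)=D(t)^\top$ be any smooth square matrices of size $d-1$, and let
\begin{equation}\label{eq:H}
H_t=-\tfrac12\mu^2+H_t^\perp,\qquad
H^\perp_t=\tfrac12|w-B(t)\zeta|^2-\tfrac12\langle D(t)\zeta,\zeta\rangle .
\end{equation}
Denote by $\Phi_t^{t'}$ the linear flow of this Hamiltonian from time $t$ to time $t'$.

For a function $V(\xi)$ put $K_V(\xi,\eta)=(\xi,\eta+\nabla V(\xi))$. We call $K_V$ a \emph{lens} if
\begin{equation}\label{eq:V}
V(\psi,\zeta)=V_0(\psi)+\psi\,\langle b,\zeta\rangle,\qquad V_0\in C_c^\infty(\R),\quad b\in\R^{d-1}.
\end{equation}
A \emph{system of lenses} on $[t,t']$ is a composition
$$
\Phi_{t_m}^{t'}\circ K_{V^m}\circ\dots\circ\Phi_{t_1}^{t_2}\circ K_{V^1}\circ\Phi_t^{t_1},
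\qquad t\leq t_1<\dots<t_m<t',
$$
in which every $K_{V^j}$ is a lens.

\begin{proposition}\label{prop:lens}
Every smooth symplectic embedding $F\colon\Bb\to\R^{2d}$ is a $C^\infty$-limit on $\Bb$ of systems of lenses on $[0,2\pi]$.
\end{proposition}

\subsection{Some linear algebra}

Write symplectic matrices in blocks with respect to $(\xi,\eta)$. Let $\NN$ be the group of the maps $K_V$ with $V$ a quadratic form, and let $\NN^\top$ be the group of their transposes.

\begin{lemma}\label{lem:seven}
If $P_1,\dots,P_7\in\Sp(\R^{2d})$ have invertible upper right blocks, then $P_7\,\NN P_6\,\NN\cdots P_1\,\NN$ is dense in $\Sp(\R^{2d})$.
\end{lemma}

\begin{proof}
For an invertible matrix $\beta$ let
$$
W(\beta)=\begin{bmatrix}0&\beta\\-(\beta^\top)^{-1}&0\end{bmatrix}.
$$
The symplectic matrices with upper right block $\beta$ are exactly the elements of $\NN\,W(\beta)\,\NN$. Conjugation by $W(\beta)$ exchanges $\NN$ and $\NN^\top$. Moving the seven factors $W$ to the left, we see that the set in the statement is a left translate of
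$$
\mathcal Q=\NN\NN^\top\NN\NN^\top\NN\NN^\top\NN .
$$
If $\beta$ is symmetric, then
$$
W(\beta)=\begin{bmatrix}I&0\\-\beta^{-1}&I\end{bmatrix}
\begin{bmatrix}I&\beta\\0&I\end{bmatrix}
\begin{bmatrix}I&0\\-\beta^{-1}&I\end{bmatrix}\in\NN\NN^\top\NN .
$$
By a theorem of Frobenius, any real invertible $\beta$ is a product $\beta_1\beta_2$ of two real symmetric matrices, and $W(\beta)=W(\beta_1)W(-I)W(\beta_2)$. Hence $\mathcal Q$ contains every symplectic matrix with invertible upper right block. These matrices are dense.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:lens}}

Let $\GG$ be the set of symplectomorphisms of $\R^{2d}$ which, for every $t$, are limits of systems of lenses on $[t,t+\tau_j]$ for some sequence $\tau_j\to0$. Limits are taken in $C^\infty$ on compact sets. The set $\GG$ is closed under limits. It is also closed under composition, because systems on adjacent intervals can be concatenated. It contains all lenses, and hence $K_{V_0(\psi)}$ for every smooth $V_0$. Any composition obtained by inserting elements of $\GG$ between the factors of $\Phi_t^{t'}$, at times before $t'$, is a limit of systems of lenses on $[t,t']$.

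\smallskip
\emph{Step 1: $\GG$ contains the group $\operatorname{SL}_2(\R)$ acting on $(\psi,\mu)$.}
Insert the potentials $\frac12a_j\psi^2$, $j=1,2,3$, at the times $t$, $t+\tau$ and $t+2\tau$. The action on $(\zeta,w)$ is $I+O(\tau)$, independently of the $a_j$. The action on $(\psi,\mu)$ is
$$
\begin{bmatrix}1&0\\a_3&1\end{bmatrix}
\begin{bmatrix}1&-\tau\\0&1\end{bmatrix}
\begin{bmatrix}1&0\\a_2&1\end{bmatrix}
\begin{bmatrix}1&-\tau\\0&1\end{bmatrix}
\begin{bmatrix}1&0\\a_1&1\end{bmatrix}.
$$
Its upper right entry $a_2\tau^2-2\tau$ can be prescribed. When this entry is non-zero, $a_1$ and $a_3$ prescribe the diagonal entries. So for every $\tau$ we obtain all the unimodular matrices with non-zero upper right entry. Now let $\tau\to0$.

\smallskip
\emph{Step 2: $\GG$ contains $\NN$.}
The flow of the Hamiltonian $\psi\langle b,\zeta\rangle$ lies in $\GG$. Conjugating by a rotation from Step 1, so does the flow of $\mu\langle b',\zeta\rangle$. The Poisson bracket of these two functions is $\pm\langle b,\zeta\rangle\langle b',\zeta\rangle$, and it commutes with both. Its flow therefore consists of group commutators of the two flows, and lies in $\GG$. The forms $\psi^2$, $\psi\langle b,\zeta\rangle$ and $\langle b,\zeta\rangle\langle b',\zeta\rangle$ span all quadratic forms in $\xi$.

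\smallskip
\emph{Step 3: $\GG$ contains $\Sp(\R^{2d})$.}
The upper right block of $\Phi_t^{t+\tau}$ is $\tau\operatorname{diag}(-1,I)+O(\tau^2)$, which is invertible for small $\tau>0$. Apply Lemma~\ref{lem:seven} to the flows over seven consecutive intervals of length $\tau$. By Step 2, every linear symplectic map is a limit of systems of lenses on $[t,t+7\tau]$, and $\tau$ is arbitrarily small.

\smallskip
\emph{Step 4: conclusion.}
Every non-zero linear form $l$ on $\R^{2d}$ is carried to $\psi$ by a linear symplectic map. So $\GG$ contains the flows of all the Hamiltonians $l^j$, and these functions span the polynomials.

Let $F'=(\Phi_0^{2\pi})^{-1}\circ F$. This embedding is joined to the inclusion of $\Bb$ by a smooth path of symplectic embeddings: rescale it to its derivative at the origin, and use that the affine symplectic group is connected. Hence $F'$ is the restriction of the time-one map of a time-dependent Hamiltonian. Approximate this Hamiltonian, on a large ball, by one which is polynomial and piecewise constant in time. The Lie--Trotter formula then shows that $F'$ is a $C^\infty$-limit on $\Bb$ of compositions of flows of functions $l^j$, that is, of elements of $\GG$. Inserting such an element at time $0$ in $\Phi_0^{2\pi}$ finishes the proof. \qed

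\section{Proof of Theorem~\ref{thm:real}}\label{sec:real}

We start from the body $\phi_n$ of \eqref{eq:phin} and its periodic orbit with vertices $\phi_n(i\omega,0)$. The angles $\theta_i$ of this orbit are comparable to $\omega$, since $(e_i-e_{i-1})/\omega$ is close to $\kappa\sigma N$. Let $N_n$ be the inward normal of $\phi_n$, and let $s_n$ be the arc length of $\tilde c=\phi_n(\cdot,0)$.

\subsection{Expansion of a chord}

Let $\ell_x^\perp(\zeta,\dot\zeta)$ be the quadratic term of the Taylor series at the origin of the function $(\zeta,\dot\zeta)\mapsto|D\phi(x,\zeta)(1,\dot\zeta)|$. By \eqref{eq:frame} this function equals $(\sigma^2+\sigma|\dot\zeta|^2)^{1/2}$ at $\zeta=0$. Therefore
$$
\ell^\perp_x=\tfrac12|\dot\zeta|^2+\langle B(x)\zeta,\dot\zeta\rangle+\tfrac12\langle D(x)\zeta,\zeta\rangle
$$
for some smooth periodic matrices $B$ and $D$. We use these matrices in \eqref{eq:H}, so that $H^\perp_x$ is the Legendre transform of $\ell^\perp_x$.

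Consider the chord from $(\phi_n-hN_n)(x,z)$ to $(\phi_n-h'N_n)(x',z')$, where $x$ is near $i\omega$, $x'$ is near $(i+1)\omega$, and $h,h'$ are small numbers. Introduce the variables
$$
u=\Bigl(\frac{x+x'}2-(i+\tfrac12)\omega,\ \frac{x'-x}\omega-1\Bigr),\quad
Z=\Bigl(\frac{z+z'}2,\ \frac{z'-z}\omega\Bigr),\quad
\mathbf h=\frac{(h,h')}\omega ,
$$
and write the length of the chord as $s_n(x')-s_n(x)+\omega\,G_i(u,Z,\mathbf h)$.

\begin{lemma}\label{lem:exp}
In a fixed neighbourhood of the origin,
\begin{multline}\label{eq:G}
G_i=\omega^2A(u)+\omega^2\langle C(u),Z\rangle+Q(u,Z)[Z,Z]\\
+\omega\langle\Theta(u,Z),\mathbf h\rangle+Q'(u,Z,\mathbf h)[\mathbf h,\mathbf h],
\end{multline}
where $A,C,Q,\Theta,Q'$ and all their derivatives are bounded uniformly in $n$ and $i$. Moreover,
\begin{gather*}
A(u)=-\tfrac16(1+u_2)^3+O(\omega^2),\qquad
Q(0,0)=\ell^\perp_{i\omega}+O(\omega),\\
\Theta(0,0)=\omega^{-1}(\sin\theta_i,\sin\theta_{i+1}).
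\end{gather*}
\end{lemma}

\begin{proof}
The chord vector divided by $\omega$ is a function of $(u,Z,\mathbf h)$ with uniformly bounded derivatives, and it is bounded away from zero near the origin. Hence $G_i$ has uniformly bounded derivatives. We expand it to first order in $\mathbf h$, and then expand $G_i(u,Z,0)$ to first order in $Z$. The two remainders define $Q'$ and $Q$. The value of $Q(0,0)$ follows from $\phi_n-\phi=O(\omega^2)$. Three coefficients remain to be examined. We put $y=x'-x=\omega(1+u_2)$.

For $Z=0$ and $\mathbf h=0$, apply \eqref{eq:chord} to $\tilde c=c+O(\omega^2)$. This gives $\omega G_i=-y^3(\frac16+O(\omega^2))$, which is the assertion about $A$.

Next let $e$ be the direction of $(\tilde c(x')-\tilde c(x))/y$, and let $\tilde E_j=\partial_{z_j}\phi_n(\cdot,0)$. The coefficients of the two components of $Z$ in the linear term are
$$
(1+u_2)\Bigl\langle e,\frac{\tilde E_j(x')-\tilde E_j(x)}{y}\Bigr\rangle
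\qquad\text{and}\qquad
\Bigl\langle e,\frac{\tilde E_j(x')+\tilde E_j(x)}{2}\Bigr\rangle .
$$
Replacing $\phi_n$ by $\phi$ changes the two scalar products by $O(\omega^2)$. They then become smooth functions of $(\bar x,y)$, even in $y$, which vanish at $y=0$ by \eqref{eq:frame}. So both are $O(\omega^2)$ as functions of $u$.

Finally, at $\mathbf h=0$ the derivative of $G_i$ with respect to the first component of $\mathbf h$ is
$$
\frac{\langle\phi_n(q')-\phi_n(q),N_n(q)\rangle}{|\phi_n(q')-\phi_n(q)|},\qquad q=(x,z),\quad q'=(x',z').
$$
The numerator vanishes to second order on the diagonal. So the quotient is $O(\omega)$ as a function of $(u,Z)$, and its value at the origin is $\sin\theta_i$. The second component is treated in the same way.
\end{proof}

\subsection{The perturbation}

By Proposition~\ref{prop:lens} there is a system of lenses on $[0,2\pi]$, with times $t_j$ and potentials $V^j$, at $C^k$-distance less than $\delta/2$ from $F$ on $\Bb$. We first spread its lenses over short intervals. For small $\tau>0$, choose a smooth $g\colon\T\to[0,1]$ that is positive exactly on the intervals $(t_j,t_j+3\tau)$ and equal to $1$ on $I_j=[t_j+\tau,t_j+2\tau]$. Put $V_t=V^j/\tau$ for $t\in I_j$, and $V_t=0$ for all other $t$. As $\tau\to0$, the time-$2\pi$ map of
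\begin{equation}\label{eq:Ht}
\tilde H_t=-\tfrac12\mathbf 1_{\{g(t)=0\}}\,\mu^2+H^\perp_t-V_t(\xi)
\end{equation}
converges to the system of lenses, in $C^\infty$ on compact sets. Fix $\tau$ and $g$ so that this map is also at distance less than $\delta/2$ from $F$.

We may assume that $3\leq r<4$. Fix $\varepsilon\in(0,\frac12)$ so small that $(4-r)(1-\varepsilon)>4\varepsilon(r-3)$, and define
$$
\rho_i=\omega^{-(1-\varepsilon)g(i\omega)},\qquad
a_i=-\frac{\rho_{i+1}-2\rho_i+\rho_{i-1}}{\omega^2\rho_i},\qquad
\Lambda=\omega^{\varepsilon-1}|\log\omega| .
$$
The number $\rho_i\geq1$ is the magnification at the $i$-th vertex. We have
\begin{equation}\label{eq:rho}
\rho_i=O(\Lambda),\quad \frac{\rho_{i+1}-\rho_i}{\omega}=O(\Lambda),\quad
a_i=O(\log^2\omega),\quad a_i\rho_i^2=O(\Lambda^2),
\end{equation}
and $\omega\Lambda\to0$. Near the $i$-th vertex we use the coordinates $\xi_i=(\psi_i,\zeta_i)$ given by
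\begin{equation}\label{eq:scale}
x=i\omega+\omega^3\rho_i\,\psi_i,\qquad z=\omega^4\zeta_i .
\end{equation}
Put $U_i(\xi)=\frac12a_i\rho_i^2\psi^2+V_{i\omega}(\xi)$ and
$$
h(x,z)=\sum_i\frac{\omega^9}{2\sin\theta_i}\,\chi\Bigl(\frac{x-i\omega}\omega,\frac z\omega\Bigr)\,U_i(\xi_i),
\qquad
\tilde\phi_n=\phi_n-hN_n .
$$
The terms of the sum have disjoint supports.

\begin{lemma}\label{lem:small}
The embeddings $\tilde\phi_n$ converge to $\phi$ in $C^r$. In particular $\tilde\phi_n\in\BB^\infty$ for large $n$.
\end{lemma}

\begin{proof}
The factor $\omega^9/(2\sin\theta_i)$ is $O(\omega^8)$, and $\omega^3\rho_i=\omega^{2+\varepsilon}$ whenever $V_{i\omega}\neq0$. By \eqref{eq:V}, each term of $h$ is thus a cutoff at scale $\omega$ times a bounded combination of functions
$$
\omega^2a_i(x-i\omega)^2,\qquad
\omega^{2-\varepsilon}(x-i\omega)\langle b,z\rangle,\qquad
\omega^8\,V_0\Bigl(\frac{x-i\omega}{\omega^{2+\varepsilon}}\Bigr),
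$$
where $b$ and $V_0$ range over a fixed finite set. After the cutoff, the first two have $C^j$-norm $O(\omega^{4-\varepsilon-j})$, and the third has $C^j$-norm $O(\omega^{8-(2+\varepsilon)j})$. Hence $\|h\|_{C^3}=O(\omega^{1-\varepsilon})$ and $\|h\|_{C^4}=O(\omega^{-4\varepsilon})$. By interpolation and the choice of $\varepsilon$, $\|h\|_{C^r}\to0$.
\end{proof}

\subsection{The rescaled generating functions}

Let $L_i(\xi_i,\xi_{i+1})$ be the chord length of $\tilde\phi_n$ in the coordinates \eqref{eq:scale}. We regard it as a function of
$$
\bar\xi=\frac{\xi_i+\xi_{i+1}}2,\qquad \dot\xi=\frac{\xi_{i+1}-\xi_i}\omega .
$$
These variables are kept in an arbitrary fixed bounded set. On this set the cutoffs in $h$ are equal to $1$ for large $n$.

A family of functions of the form $k_i+\beta_{i+1}(\xi_{i+1})-\beta_i(\xi_i)$, with $k_i$ constant and $\beta_{i+n}=\beta_i$, will be called \emph{telescoping}. Adding such a family to the generating functions does not change the orbits. It only translates the momentum at the $i$-th vertex by $\nabla\beta_i$.

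\begin{lemma}\label{lem:lag}
Up to a telescoping family, $\omega^{-8}L_i=\omega\,\ell_i(\bar\xi,\dot\xi)$, where
\begin{equation}\label{eq:lag}
\ell_i=-\tfrac12\rho_i\rho_{i+1}\dot\psi^2+\ell^\perp_{i\omega}(\bar\zeta,\dot\zeta)+V_{i\omega}(\bar\xi)+O(\omega\Lambda).
\end{equation}
\end{lemma}

\begin{proof}
The terms $s_n(x')-s_n(x)$ are telescoping. So are the constant and linear parts of $G_i(u,Z,0)$, because the points $\phi_n(i\omega,0)$ form a billiard orbit of $\phi_n$. We discard them and divide the rest of \eqref{eq:G} by $\omega^8$.

By \eqref{eq:rho} and \eqref{eq:scale}, as functions of $(\bar\xi,\dot\xi)$ we have
$$
u=O(\omega^3\Lambda),\quad
u_2=\omega^2(\rho_{i+1}\psi_{i+1}-\rho_i\psi_i),\quad
Z=\omega^4(\bar\zeta,\dot\zeta),\quad
\mathbf h=O(\omega^7\Lambda^2).
$$
The five terms of \eqref{eq:G} therefore contribute, in order,
\begin{align*}
&-\tfrac12\omega^{-2}(\rho_{i+1}\psi_{i+1}-\rho_i\psi_i)^2+O(\omega^2\Lambda^2+\omega^3\Lambda^3),\\
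&O(\omega\Lambda),\\
&\ell^\perp_{i\omega}(\bar\zeta,\dot\zeta)+O(\omega),\\
&\tfrac12U_i(\xi_i)+\tfrac12U_{i+1}(\xi_{i+1})+O(\omega^3\Lambda^3),\\
&O(\omega^6\Lambda^4).
\end{align*}
All the errors are $O(\omega\Lambda)$. Up to a telescoping family, the main part of the fourth line equals $U_i(\xi_i)$. For the first line we use Jacobi's identity
\begin{multline*}
(\rho_{i+1}\psi_{i+1}-\rho_i\psi_i)^2=\rho_i\rho_{i+1}(\psi_{i+1}-\psi_i)^2\\
+\rho_{i+1}(\rho_{i+1}-\rho_i)\psi_{i+1}^2-\rho_i(\rho_{i+1}-\rho_i)\psi_i^2 .
\end{multline*}
Up to a telescoping family, its last two terms add up to $\omega^2a_i\rho_i^2\psi_i^2$. Their contribution cancels the term $\frac12a_i\rho_i^2\psi_i^2$ of $U_i$ exactly. What remains of $U_i$ is $V_{i\omega}(\xi_i)=V_{i\omega}(\bar\xi)+O(\omega)$.
\end{proof}

\subsection{Convergence of the return map}

Define the momentum at the $i$-th vertex by $\eta_i=(\mu_i,w_i)=-\partial_{\xi_i}(\omega\ell_i)$. It is $\omega^{-8}$ times the canonical momentum of $T^*S$, plus the gradient of a function of $\xi_i$. Thus $(\xi_i,\eta_i)$ are coordinates on the phase space in which the symplectic form is a constant multiple of the standard one. The coordinates for $i=0$ and $i=n$ coincide. By \eqref{eq:gen}, the billiard map of $\tilde\phi_n$ is given in these coordinates by
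$$
\eta_i=\partial_{\dot\xi}\ell_i-\tfrac\omega2\,\partial_{\bar\xi}\ell_i,\qquad
\xi_{i+1}=\xi_i+\omega\dot\xi,\qquad
\eta_{i+1}=\eta_i+\omega\,\partial_{\bar\xi}\ell_i .
$$

The only unbounded coefficient in \eqref{eq:lag} is $\rho_i\rho_{i+1}\geq1$, and it does not appear in $\partial_{\bar\xi}\ell_i$. So the first equation reads
$$
\dot\psi=-\frac{\mu_i+O(\omega\Lambda)}{\rho_i\rho_{i+1}},\qquad
\dot\zeta=w_i-B(i\omega)\zeta_i+O(\omega\Lambda),
$$
where the errors are functions of $(\xi_i,\dot\xi)$. For $(\xi_i,\eta_i)$ in any fixed ball and $n$ large, the contraction principle gives a bounded solution $\dot\xi$, and the same estimates hold for it as a function of $(\xi_i,\eta_i)$. In particular the coordinates cover any fixed ball. Substituting in the other two equations, we find
\begin{equation}\label{eq:euler}
(\xi_{i+1},\eta_{i+1})=(\xi_i,\eta_i)+\omega\,\mathcal X_i(\xi_i,\eta_i)+O(\omega^2\Lambda),
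\end{equation}
where $\mathcal X_i$ is the Hamiltonian vector field of
$$
-\frac{\mu^2}{2\rho_i\rho_{i+1}}+H^\perp_{i\omega}-V_{i\omega}(\xi).
$$

The fields $\mathcal X_i$ are globally Lipschitz, uniformly in $n$ and $i$. The coefficient $1/(\rho_i\rho_{i+1})$ lies in $(0,1]$. It equals $1$ when $g(i\omega)=g((i+1)\omega)=0$, and it tends to zero uniformly for $i\omega$ in any compact subset of $\{g>0\}$. Hence \eqref{eq:euler} is an Euler scheme for the Hamiltonian \eqref{eq:Ht}, and the sum of its local errors over the $n$ steps tends to zero, with all derivatives, on bounded sets. By the discrete Gronwall inequality, applied to the scheme and to its derivatives, the orbits starting in $\Bb$ stay bounded. Also, the composition of the $n$ steps converges in $C^\infty(\Bb)$ to the time-$2\pi$ map of \eqref{eq:Ht}.

Let $\Psi$ be the inverse of the chart $(\xi_0,\eta_0)$, restricted to a closed ball whose interior contains $\Bb$ and the $\delta$-neighbourhood of $F(\Bb)$. For large $n$, the map $\Psi^{-1}\circ f^n\circ\Psi$ is a renormalized iterate at $C^k$-distance less than $\delta$ from $F$. By \eqref{eq:scale}, the points of $f^i(\Psi(\Bb))$ satisfy $x=i\omega+O(\omega^{2+\varepsilon})$, so these sets are pairwise disjoint for $0\leq i<n$. Together with Lemma~\ref{lem:small}, this proves Theorem~\ref{thm:real}. \qed

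\end{document}
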